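\documentclass[a4paper]{amsart}
\allowdisplaybreaks
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,esint}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cl}{\mathsf c}
\newcommand{\hcl}{\hat{\mathsf c}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\weak}{\rightharpoonup}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[$L^\infty$-metrics with scalar curvature bounded from below]
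{Second derivative estimates, compactness and regularity for
$L^\infty$-metrics with scalar curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider smooth metrics $g$ on a closed manifold $(M^n,h)$ with
$\Lambda^{-1}h\le g\le\Lambda h$ and scalar curvature not less than $\kappa$,
where $n$ and $\Lambda$ are arbitrary. We show that these conditions imply a
uniform estimate $\|\nabla^2u\|_{L^q}\le C\|\Delta u\|_{L^2}$ for some
$q(n,\Lambda)>0$. We deduce that any sequence of such metrics subconverges to a
measurable Riemannian metric, with convergence of the volume, the spectrum and
the $d_p$-distances, and that the lower bound holds for the distributional scalar
curvature of the limit wherever this is defined. We also show that a continuous
metric which is a uniform limit of smooth metrics with a common lower scalar
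curvature bound is of class $W^{1,q}$ in harmonic coordinates for every $q<2$.
This fails for $q=2$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study the regularity which a lower bound on the scalar curvature
forces on a Riemannian metric. Throughout, $(M^n,h)$ is a smooth, connected,
closed Riemannian manifold, $n\ge2$, and for $\La\ge1$, $\kappa\in\R$ we set
\[
 \cM(\La,\kapp)=\{\,g\text{ a smooth metric on }M:\
 \La^{-1}h\le g\le\La h,\ \ \Sc_g\ge\kappa\,\}.
\]
Here $\Sc_g$ is the scalar curvature. The volume measure of $g$ is denoted by
$dg$. A measurable metric lying between two positive multiples of $h$ is called
an \emph{$L^\infty$-metric}. If $\La$ is close to $1$, then we are in the
\emph{almost continuous} setting of Litzinger--Simon \cite{LS}, where the
Ricci--DeTurck flow of Simon \cite{Simon} is available. We are also interested in
large $\La$, where no general smoothing procedure is known.

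By Bochner's formula, a lower bound on the Ricci curvature allows one to estimate
the Hessian of a function by its Laplacian. Much of the structure theory of Ricci
limit spaces rests on this. Our first result shows that an estimate of this kind
survives when only the scalar curvature is bounded from below.

\begin{thm}\label{main0}
For any $n\ge2$ and $\La\ge1$ there exists $q=q(n,\La)>0$ such that the following
holds.
\begin{enumerate}[label=(\roman*)]
\item All $g\in\cM(\La,\kappa)$ and $u\in C^\infty(M)$ satisfy
\[
 \Big(\int_M|\nabla^2u|_g^q\,dg\Big)^{1/q}\le C\|\Delta_gu\|_{L^2(M)},
 \qquad \int_M|\Sc_g|^{q/2}\,dg\le C,
\]
where $\nabla$ is the Levi-Civita connection of $g$ and $C=C(M,h,\La,\kappa)$.
\item For any $q\in(0,2)$ there exists $\La(n,q)>1$ such that, for
$\La\le\La(n,q)$, these estimates hold with this $q$, with
$\|\Delta_gu\|_{L^n(M)}$ in place of $\|\Delta_gu\|_{L^2(M)}$, and with $C$
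depending also on $q$.
\end{enumerate}
\end{thm}

The curvature assumption is needed for every $q>0$, and an upper bound is no
substitute. For a non-constant smooth periodic function $b$, the metrics
\begin{equation}\label{osc}
 g_i=dx^2+e^{2b(ix)}dy^2+e^{-2b(ix)}dz^2
\end{equation}
on the three-torus have scalar curvature $-2i^2b'(ix)^2\le0$. The function $\sin y$
has bounded Laplacian, but its Hessian is of size $i$ on a set of fixed measure.

Theorem~\ref{main0} resembles the $W^{2,q}$-estimate of Lin \cite{Lin} for
equations in non-divergence form, whose small exponent also depends on the
ellipticity. In dimension three, Hessian estimates for harmonic functions under a
scalar curvature bound come from the level set formula of Stern \cite{Stern}: see
for example Bray--Kazaras--Khuri--Stern \cite{BKKS} and Dong--Song \cite{DS}. That
formula uses the Gauss--Bonnet theorem. To the best of our knowledge the Hessian
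estimate above is new for $n\ge4$, even when $\La$ is close to $1$. The bound on
$\Sc_g$ in (ii) goes back to Lee--Naber--Neumayer \cite{LNN}, who obtained it by
Ricci flow assuming almost Euclidean entropy. In (i) nothing is assumed to be
small.

We then apply the estimate to limits. The class $\cM(\La,\kappa)$ is not compact
for the convergence of tensors, since a metric may be pulled back by rapidly
oscillating bi-Lipschitz diffeomorphisms. The next theorem shows that the geometry
itself cannot oscillate. For $p\in(n,\infty)$ we use the distance
$d_{p,g}(x,y)=\sup\{u(x)-u(y):\int_M|du|_g^p\,dg\le1\}$ of \cite{LNN}.

\begin{thm}\label{main1}
Let $n\ge2$, $\La\ge1$, $\kappa\in\R$, and let $g_i\in\cM(\La,\kappa)$ be any
sequence. After taking a subsequence, there exists an $L^\infty$-metric $g$ on $M$
such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\vol_{g_i}(E)\to\vol_g(E)$ for every Borel set $E\subseteq M$.
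\item If $u_i\in C^\infty(M)$, $u_i\to u$ in $L^2$, and $\Delta_{g_i}u_i$ is
bounded in $L^2$, then $(\Delta_{g_i}u_i)\,dg_i\to(\Delta_gu)\,dg$ weakly and
$|du_i|_{g_i}\to|du|_g$ strongly in $L^2$. The eigenvalues of $\Delta_{g_i}$
converge to those of $\Delta_g$, and $d_{p,g_i}\to d_{p,g}$ uniformly for every
$p\in(n,\infty)$.
\item For every $\ep>0$ there are finitely many bounded one-forms $\be^a$, with
$d\be^a\in L^2(M)$ and $\langle\be^a,\be^b\rangle_g\in W^{1,2}(M)$, which span
$T^*M$ outside a set of measure at most $\ep$.
\item On any open set where $g\in W^{1,2}_{\mathrm{loc}}$, we have
$\Sc_g\ge\kappa$ in the distributional sense of Lee--LeFloch \cite{LL}.
\end{enumerate}
If the tensors $g_i$ converge in measure, then $g$ is their limit.
\end{thm}

The metric $g$ is determined by the limit of the Laplacians, so (i) is a scalar
curvature counterpart of the volume convergence theorem of Colding \cite{Colding}.
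It fails for the sequence \eqref{osc}, where volume is lost in the limit. The
quantities in (iii) are those which enter the Koszul formula for the Levi-Civita
connection. We do not assert convergence of the Riemannian distances, which are
known to behave badly under scalar curvature bounds: see \cite{LNN},
Lee--Topping \cite{LT} and Kazaras--Xu \cite{KX}.

Compactness under lower scalar curvature bounds is the subject of conjectures of
Gromov and Sormani \cite{Sormani}, which are formulated with different hypotheses
and a different topology. Limits with Sobolev regularity and non-negative
distributional scalar curvature were obtained under symmetry assumptions by
Park--Tian--Wang \cite{PTW} and Tian--Wang \cite{TW}, and a $d_p$-compactness
theorem for almost Euclidean entropy is proved in \cite{LNN}. Part (iv) extends
the theorem of Gromov \cite{Gromov} and Bamler \cite{Bamler} on $C^0$-limits. For
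recent quantitative forms of that theorem see Mazurowski--Yao \cite{MY}, who also
treat a case of convergence in measure in dimension three, and Lee \cite{Lee}.

Our last result concerns continuous and almost continuous metrics. For a
continuous metric, lower scalar curvature bounds can be defined by approximation
or by the Ricci--DeTurck flow: see \cite{Gromov} and Burkhardt-Guim \cite{BG}. The
distributional definition requires a weak derivative of the metric. The two
approaches have been compared by Jiang--Sheng--Zhang \cite{JSZ}, Litzinger--Simon
\cite{LS} and Lee--Litzinger--Simon \cite{LLS}, in each case \emph{assuming} that
the metric lies in a Sobolev space $W^{1,p}$. We show that a weak derivative is a
\emph{consequence} of the curvature bound.

\begin{thm}\label{main2}
\begin{enumerate}[label=(\roman*)]
\item Let $g$ be a continuous metric which is locally a uniform limit of smooth
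metrics with a common lower bound on the scalar curvature. Then every point has a
neighbourhood $U$ and a homeomorphism $y:U\to V\subseteq\R^n$ with $g$-harmonic
components, such that $y,y^{-1}\in W^{1,P}_{\mathrm{loc}}$ for all $P<\infty$, and
the coefficients of $g$ in this chart satisfy
\[
 g_{ab},\ g^{ab}\in W^{1,q}_{\mathrm{loc}}(V)\qquad\text{for all }q\in[1,2).
\]
\item For any $q\in[1,2)$ and $P\in(n,\infty)$ there exists $\La=\La(n,q,P)>1$
such that charts as in (i), with these exponents, exist for every
$L^\infty$-metric which is a limit in measure of metrics in $\cM(\La,\kappa)$.
\end{enumerate}
\end{thm}

The Ricci--DeTurck flow of an almost continuous metric $g_0$ remains almost
continuous \cite{Simon} and attains $g_0$ in $L^2$ \cite[Theorem~1.1]{LS}. So
Theorems~\ref{main1} and \ref{main2}(ii) apply whenever $g_0$ is close enough to
$h$ and this flow has scalar curvature bounded from below. They thus provide
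converses to \cite[Theorem~1.3]{LS}.

A change of coordinates is necessary in Theorem~\ref{main2}, as one sees by
pulling back a flat metric by a $C^1$-diffeomorphism. The exponent $q=2$ cannot be
reached: see Remark~\ref{sharp}. We do not know the best value of $q(n,\La)$ in
Theorem~\ref{main0}(i).

The proofs use spinors on coordinate balls, so $M$ need not be spin. By an index
argument, every ball carries a spinor of controlled energy which is not small on a
definite fraction of the ball. A convex minimization problem combines these, over
all scales, into one spinor $\Psi$ which is small only on a small set. We then
estimate $\nabla^2u$ by applying a Calder\'on--Zygmund argument to the Clifford
product of $du$ and $\Psi$. The index argument is of the type used by Vafa--Witten
\cite{VW} and Cecchini--Zeidler \cite{CZ}. Estimates which hold away from the set
where a spinor is small appear in Bray--Finster \cite{BF} and Finster--Kath
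\cite{FK}.

\section{Dirac operators with a potential}

In Sections~2--4 we work on subsets of $\R^n$. We write $\delta$ for the Euclidean
metric, $B_r(x)$ for its balls, $B_r=B_r(0)$, $\partial$ for the coordinate
derivative, and $|E|$ for Lebesgue measure. A metric $g$ is \emph{$\La$-bounded}
if $\La^{-1}\delta\le g\le\La\delta$. Unless stated otherwise, $c$ and $C$ are
positive constants depending only on $n$, $\La$ and the exponents involved.

For such $g$, $\Delta_g$ is uniformly elliptic and in divergence form. We use the
De~Giorgi--Moser local bound \cite[Theorem~8.17]{GT}, and the interior estimate of
Meyers \cite{Meyers}: for some $P=P(n,\La)>2$ and balls $B'\Subset B$,
\begin{equation}\label{meyers}
 \|du\|_{L^P(B')}\le C(n,\La,B',B)\big(\|du\|_{L^2(B)}+\|\Delta_gu\|_{L^2(B)}\big).
\end{equation}
If $\La-1$ is small, depending on $n$ and a prescribed $P<\infty$, then
\eqref{meyers} holds for this $P$ with $\|\Delta_gu\|_{L^n(B)}$ on the right.

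Let $g$ be smooth, with orthonormal frame $e_a=g^{-1/2}\partial_a$. Let $\Sp$ be
the trivial bundle with fibre the exterior algebra of $\R^n$, and let $\cl_a$ and
$\hcl_a$ be the difference and the sum of exterior and interior multiplication by
the $a$-th basis vector. Then
\[
 \cl_a\cl_b+\cl_b\cl_a=-2\delta_{ab},\qquad
 \hcl_a\hcl_b+\hcl_b\hcl_a=2\delta_{ab},\qquad
 \cl_a\hcl_b+\hcl_b\cl_a=0 .
\]
We set $\cl(X)=\sum_ag(X,e_a)\cl_a$ for vectors $X$, which we identify with
one-forms, and $\hcl(\xi)=\sum_a\xi^a\hcl_a$ for $\xi\in\R^n$. The spin connection
and the Dirac operator are
\[
 \nabla_X=\partial_X+\tfrac14\sum_{a,b}g(\nabla_Xe_a,e_b)\cl_a\cl_b,\qquad
 D=\sum_a\cl_a\nabla_{e_a}.
\]
The connection is metric, and $\cl$ and the $\hcl_a$ are parallel. We have the
Schr\"odinger--Lichnerowicz formula \cite[II.8]{LM} and Kato's inequality,
\begin{equation}\label{lich}
 D^2=\nabla^*\nabla+\tfrac14\Sc_g,\qquad \big|d|\psi|\big|\le|\nabla\psi|.
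\end{equation}
The same holds on the direct sum $\Sp^N$ of $N$ copies of $\Sp$. No constant below
depends on $N$.

On $B_1$ we define
\[
 \varrho=1-|x|,\qquad f=\frac1{2(1-|x|^2)},\qquad
 \Phi_0=\partial f=\frac{x}{(1-|x|^2)^2},\qquad \phi_0=e^{-f}.
\]
Note that $I\le\partial^2f\le C\varrho^{-3}I$. For a locally Lipschitz map $\Phi$
into $\R^n$ let
\[
 W_{g,\Phi}=|\Phi|^2-\tr\sqrt{\big(\langle d\Phi^a,d\Phi^b\rangle_g\big)_{ab}}\,,
 \qquad W_g=W_{g,\Phi_0}.
\]
If $g$ is $\La$-bounded, then $c\varrho^{-4}-C\le W_g\le C\varrho^{-4}$.

\begin{lem}\label{index}
Let $g$ be smooth near $\overline{B_1}$, and let $\Phi:B_1\to\R^n$ be locally
Lipschitz and equal to $\Phi_0$ near $\partial B_1$. Then there exists
$\psi\in W_0^{1,2}(B_1;\Sp)$ with $\int|\psi|^2dg=1$ and
\[
 \int_{B_1}\big(|D\psi|^2+W_{g,\Phi}|\psi|^2\big)\,dg\le0 .
\]
\end{lem}

\begin{proof}
In this proof constants may depend on $g$ and $\Phi$. Extend $g$ smoothly to
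$\R^n$ so that it is Euclidean outside a compact set. For $r<1$ close to $1$ put
$\mu=(1-r^2)^{-2}$, and let $\Phi_r=\Phi$ on $B_r$ and $\Phi_r=\mu x$ elsewhere.
This map is Lipschitz. Consider $\mathcal B=D+\hcl(\Phi_r)$ on
$\mathcal H=\{\psi\in W^{1,2}:|x|\psi\in L^2\}$. We have
\[
 \mathcal B^2=D^2+|\Phi_r|^2+\sum_a\cl_a\hcl(\partial_{e_a}\Phi_r).
\]
By the singular value decomposition, the norm of the last term is at most the sum
of the singular values of $d\Phi_r$. Hence
\begin{equation}\label{Bsq}
 \int|\mathcal B\psi|^2dg\ge
 \int\Big(|\nabla\psi|^2+\big(\tfrac14\Sc_g+W_{g,\Phi_r}\big)|\psi|^2\Big)dg .
\end{equation}
Since $\mathcal H$ embeds compactly in $L^2$, the operator
$\mathcal B:\mathcal H^{\mathrm{even}}\to(L^2)^{\mathrm{odd}}$ is semi-Fredholm.
This remains true along the linear homotopy from $(g,\Phi_r)$ to $(\delta,\mu x)$,
which is continuous in the operator norm. At the endpoint $\mathcal B$ is the
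operator of Witten \cite{Witten}, whose square is
$-\Delta+\mu^2|x|^2+\mu(2k-n)$ on $k$-forms. Its kernel is spanned by the function
$e^{-\mu|x|^2/2}$, and its index is $1$. So there is $\psi_r\in\mathcal H$ with
$\mathcal B\psi_r=0$ and $\int|\psi_r|^2dg=1$.

The potential in \eqref{Bsq} is at least $-C$ on $B_r$, with $C$ independent of
$r$, and at least $\mu^2/2$ outside $B_r$ when $r$ is close to $1$. Thus $\psi_r$
is bounded in $W^{1,2}$, and its $L^2$-norm outside $B_r$ tends to $0$ as $r\to1$.
A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some
$\psi\in W_0^{1,2}(B_1;\Sp)$. The claim follows from \eqref{Bsq}, Fatou's lemma
and \eqref{lich}.
\end{proof}

Let $H=\{\phi\in W_0^{1,2}(B_1):\varrho^{-2}\phi\in L^2\}$, with its natural norm.
Smooth functions with compact support are dense in $H$. For a measurable
$\La$-bounded metric $g$ and $\kappa\in\R$ we define the quadratic form
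\[
 \cE_{g,\kappa}(\phi)=\int_{B_1}\Big(|d\phi|_g^2+\big(\tfrac\kappa4+W_g\big)\phi^2\Big)dg .
\]
If $g$ is smooth and $\Sc_g\ge\kappa$, then the spinor of Lemma~\ref{index} for
$\Phi=\Phi_0$ satisfies $\cE_{g,\kappa}(|\psi|)\le0$, by \eqref{lich}. This is an
equality in the flat case: since $W_\delta=|\partial f|^2-\Delta f$,
\begin{equation}\label{flat}
 \cE_{\delta,0}(\phi)=\int_{B_1}|\partial\phi+\phi\,\partial f|^2dx,
\end{equation}
which vanishes exactly on the multiples of $\phi_0$.

\begin{lem}\label{perturb}
There exists $\nu_0(n,\La)>0$ such that the following holds. Let $g$ be a
measurable $\La$-bounded metric on $B_1$ with
$\nu:=\|g-\delta\|_{L^2}+|\kappa|\le\nu_0$, and assume that
$\cE_{g,\kappa}(\phi)\le0$ for some $\phi\in H\setminus\{0\}$. Then
$\cE_{g,\kappa}(\phi_0)\le C\nu^2$, and $\|t\phi-\phi_0\|_H^2\le C\nu$ for some
$t\in\R$.
\end{lem}

\begin{proof}
We claim that, for small $\nu_0$,
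\begin{equation}\label{gap}
 \cE_{g,\kappa}(\chi)\ge c\|\chi\|_H^2\qquad\text{whenever }\textstyle\int\chi\phi_0\,dx=0 .
\end{equation}
If not, there are $g_j\to\delta$ in $L^2$, $\kappa_j\to0$ and $\chi_j$ orthogonal
to $\phi_0$ with $\|\chi_j\|_H=1$ and $\limsup\cE_{g_j,\kappa_j}(\chi_j)\le0$. As
$\cE_{g_j,\kappa_j}(\chi_j)\ge c\|\chi_j\|_H^2-C\|\chi_j\|_{L^2}^2$, a subsequence
converges weakly in $H$ and strongly in $L^2$ to some $\chi\neq0$. Lower
semicontinuity gives $\cE_{\delta,0}(\chi)\le0$. This contradicts \eqref{flat},
since $\chi$ is orthogonal to $\phi_0$.

By \eqref{gap}, a multiple of $\phi$ has the form $\phi_0+\chi$ with $\chi$
orthogonal to $\phi_0$. The coefficients of $\cE_{g,\kappa}-\cE_{\delta,0}$ are
bounded by $C\varrho^{-4}(|g-\delta|+|\kappa|)$, and $\phi_0$, $\partial\phi_0$
vanish to infinite order on $\partial B_1$. So the associated bilinear form
satisfies $|\cE_{g,\kappa}(\phi_0,\chi')|\le C\nu\|\chi'\|_H$ for all $\chi'\in H$.
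In particular $|\cE_{g,\kappa}(\phi_0)|\le C\nu$. Both assertions now follow from
\[
 0\ge\cE_{g,\kappa}(\phi_0+\chi)\ge\cE_{g,\kappa}(\phi_0)-C\nu\|\chi\|_H+c\|\chi\|_H^2 .
 \qedhere
\]
\end{proof}

From now on, $Q_0=[-\frac12,\frac12]^n$, $\Omega=B_{2n}$ and $\Omega'=B_{4n}$. The
side length of a cube $Q$ is $\ell_Q$.

\begin{defi}
A smooth $\La$-bounded metric $g$ on a neighbourhood of $\overline{\Omega'}$ is
\emph{admissible} if $\Sc_g\ge-\kappa_0$. Here
$\kappa_0=\kappa_0(n,\La)\in(0,\frac1n]$ is so small that \eqref{lich} and the
Poincar\'e inequality for $|\psi|$ give
\begin{equation}\label{coercive}
 \int\big(|\nabla\psi|^2+(1+|\Sc_g|)|\psi|^2\big)dg\le C\int|D\psi|^2dg
 \qquad\text{for all }\psi\in W_0^{1,2}(\Omega';\Sp^N).
\end{equation}
A statement holds \emph{in the almost Euclidean case} if it holds once $\La-1$ and
$\kappa_0$ are sufficiently small, depending only on $n$ and on the parameters
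prescribed in the statement.
\end{defi}

\begin{lem}\label{local}
There exist $A(n,\La)$ and $\eta(n,\La)<1$ such that the following holds. If $g$
is admissible, then for each dyadic cube $Q\subseteq Q_0$ there is
$\psi_Q\in W_0^{1,2}(\Omega;\Sp)$ with
\[
 \int|D\psi_Q|^2dg\le A\,\ell_Q^{\,n-2},\qquad |Q\cap\{|\psi_Q|<1\}|\le\eta|Q| .
\]
In the almost Euclidean case we may prescribe any $\eta>0$, and take $A=A(n)$.
\end{lem}

\begin{proof}
Rescale the ball inscribed in $Q$ to $B_1$. The rescaled metric is $\La$-bounded
and has scalar curvature at least $-1$. Lemma~\ref{index} with $\Phi=\Phi_0$ gives
$\psi$ with $\int|\psi|^2dg=1$ and $\int|D\psi|^2dg\le C$. By \eqref{lich} and the
Sobolev inequality, $|\psi|$ is bounded in $L^{2n/(n-1)}$. H\"older's inequality
then gives $|\{|\psi|\ge c\}|\ge c$. We scale back and take $\psi_Q=\psi/c$.

In the almost Euclidean case we instead rescale the concentric ball of radius
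$\sqrt n\,\ell_Q$, so that $Q$ becomes a fixed cube in $\overline{B_{1/2}}$. By
Lemma~\ref{perturb} we may normalize $\psi$ so that $|\psi|$ is as close to
$\phi_0$ in $L^2$ as we wish. Since $\phi_0>\frac12$ on $\overline{B_{1/2}}$, the
spinor $4\psi$ has the required properties.
\end{proof}

\section{Spinors which are small only on a small set}

We now combine the spinors $\psi_Q$ of all scales. The following lemma involves no
geometry.

\begin{lem}\label{weight}
For any $A\ge1$ and $\eta\in(0,1)$ there exists $\al=\al(n,A,\eta)>0$ such that
the following holds. Assume that for each dyadic cube $Q\subseteq Q_0$ we are
given $\phi_Q\in W^{1,2}(Q_0)$ with
\[
 \int_{Q_0}|\partial\phi_Q|^2dx\le A\,\ell_Q^{\,n-2},\qquad
 |Q\cap\{|\phi_Q|<1\}|\le\eta|Q| .
\]
Then for each $\tau>0$ there are numbers $t_Q\ge0$, only finitely many of them
non-zero, such that
\[
 \sum_Qt_Q\,\ell_Q^{\,n-2}+\int_{Q_0}\Big(\tau^2+\sum_Qt_Q\phi_Q^2\Big)^{-\al/2}dx
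 \le C(n,A,\eta,\al).
\]
Any prescribed $\al>0$ is allowed if $\eta\le\eta(n,A,\al)$.
\end{lem}

\begin{proof}
Let $\al>0$, to be fixed below, and put $\ell(s)=(As^{\al+2})^{1/2}$. Let
$\mathcal F$ be the finite family of dyadic cubes with $\ell_Q\ge\ell(\tau)$. We
choose $(t_Q)\in[0,\infty)^{\mathcal F}$ minimizing
\[
 A\sum_{Q\in\mathcal F}t_Q\,\ell_Q^{\,n-2}+\frac2\al\int_{Q_0}w^{-\al}dx,\qquad
 \text{where } w=\Big(\tau^2+\sum_{Q\in\mathcal F}t_Q\phi_Q^2\Big)^{1/2}.
\]
A minimizer exists, since this function is continuous and coercive.
Differentiating in $t_Q$, we see that
\begin{equation}\label{KKT}
 \int_{Q_0}w^{-\al-2}\phi_Q^2\,dx\le A\,\ell_Q^{\,n-2}\qquad\text{for }Q\in\mathcal F,
\end{equation}
with equality if $t_Q>0$. We multiply by $t_Q$ and sum. As
$|\partial w|^2\le\sum t_Q|\partial\phi_Q|^2$, this gives
\begin{equation}\label{energy}
 \int_{Q_0}|\partial w|^2dx\le A\sum_Qt_Q\,\ell_Q^{\,n-2}\le J:=\int_{Q_0}w^{-\al}dx<\infty .
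\end{equation}
It remains to bound $J$. For all dyadic $Q$ and all $s>0$ we have
\begin{equation}\label{density}
 |Q\cap\{w<s\}|\le\Big(\eta+\frac{\ell(s)^2}{\ell_Q^2}\Big)|Q| .
\end{equation}
For $Q\in\mathcal F$ this follows from \eqref{KKT}. For $Q\notin\mathcal F$ it is
trivial, since either $s\le\tau$ and the set is empty, or $\ell(s)>\ell_Q$.

Let $\theta=(1-\eta)/2$, let $K\ge1$, and put $L=\theta^{-1/2}(2K)^{(\al+2)/2}>2$.
Define $s_0$ by $L\ell(s_0)=1$. Fix $s\le s_0$, and choose $j\ge0$ with
$L\ell(s)\le2^{-j}<2L\ell(s)$. We set
\[
 Y=\{w<s\},\qquad v=\min\Big\{1,\Big(2-\frac w{Ks}\Big)_+\Big\}.
\]
Let $v_k$ be the function which on each dyadic cube of side $2^{-k}$ equals the
mean of $v$ over this cube. By \eqref{density} at the level $2Ks$ we have
$v_j\le\eta+\theta=1-\theta$. On the other hand, $v_k\to v=1$ almost everywhere on
$Y$. Hence
\[
 \theta|Y|^{1/2}\le\sum_{k\ge j}\|v_{k+1}-v_k\|_{L^2(Y)} .
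\]
On a cube $Q$ of side $2^{-k}$, the Poincar\'e inequality gives
$|v_{k+1}-v_k|^2\le C(n)4^{-k}\fint_Q|\partial v|^2$. Using \eqref{density} at the
level $s$, we obtain
\[
 \|v_{k+1}-v_k\|_{L^2(Y)}\le
 C(n)\big(2^{-k}\sqrt\eta+\min\{2^{-k},\ell(s)\}\big)\|\partial v\|_{L^2(Q_0)} .
\]
The sum of the brackets over $k\ge j$ is at most $C\ell(s)(L\sqrt\eta+\log L)$.
Therefore
\[
 s^{-\al}|\{w<s\}|\le\Theta\int_{\{Ks<w<2Ks\}}|\partial w|^2dx,\qquad
 \Theta:=\frac{C(n)A\,(L\sqrt\eta+\log L)^2}{\theta^2K^2}.
\]
We integrate against $\al\,ds/s$ over $(0,s_0)$ and use \eqref{energy}:
\[
 J=\al\int_0^\infty s^{-\al-1}|\{w<s\}|\,ds\le s_0^{-\al}+\al\Theta J .
\]
Thus $J\le2s_0^{-\al}$ as soon as $\al\Theta\le\frac12$. If $\eta$ is given, this
holds for $K=1$ and small $\al$. If $\al$ is given and $\eta\le\frac12$, we first
choose $K$ large, using that $K^{-1}\log L\to0$, and then choose $\eta$ small.
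\end{proof}

\begin{thm}\label{spinor}
There exists $\al=\al(n,\La)>0$ such that the following holds. For any admissible
$g$ and any $\ep\in(0,1)$ there are $N$ and $\Psi\in W_0^{1,2}(\Omega;\Sp^N)$ with
$|\Psi|\le1$ and
\[
 \int\big(|\nabla\Psi|^2+|\Sc_g||\Psi|^2\big)dg\le C\ep^{-2/\al},\qquad
 |Q_0\cap\{|\Psi|<1\}|\le C\ep .
\]
In the almost Euclidean case any $\al<\infty$ may be prescribed.
\end{thm}

\begin{proof}
By Lemma~\ref{local}, \eqref{coercive} and Kato's inequality, Lemma~\ref{weight}
applies to $\phi_Q=|\psi_Q|$. We take $\tau=\ep^{1/\al}$ and let $\Psi'$ have the
components $\tau^{-1}\sqrt{t_Q}\,\psi_Q$. Then $\int|D\Psi'|^2dg\le C\tau^{-2}$,
and $|Q_0\cap\{|\Psi'|<1\}|\le C\tau^\al$ by Chebyshev's inequality. Put
$\Psi=\Psi'/\max\{1,|\Psi'|\}$. As the connection is metric,
$|\nabla\Psi|\le|\nabla\Psi'|$, and the claim follows from \eqref{coercive} for
$\Psi'$.
\end{proof}

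\section{Second derivative estimates}

For a function $u$ with $du\in L^2$, the Dirac operator maps $\cl(du)\Psi$ only
into $L^1$, so \eqref{coercive} gives no uniform bound. We remedy this by changing
the spinor on a small set. As in the work of Coulhon--Duong \cite{CD} on Riesz
transforms, we use a Calder\'on--Zygmund decomposition adapted to the operator.
Here the means over cubes are replaced by projections onto harmonic spinors.

\begin{lem}\label{trunc}
Let $g$ be admissible, $s\in[1,2]$, $\ep\in(0,1)$ and
$\Xi\in W_0^{1,2}(\Omega;\Sp^N)$. Then there is
$\tilde\Xi\in W_0^{1,2}(\Omega';\Sp^N)$ with
\[
 |\{\tilde\Xi\ne\Xi\}|\le\ep,\qquad
 \|\nabla\tilde\Xi\|_{L^2}\le C\ep^{\frac12-\frac1s}\|D\Xi\|_{L^s}.
\]
\end{lem}

\begin{proof}
Let $F=D\Xi\in L^2$, which we may assume to be non-zero, and let
$\lambda=C_0\ep^{-1/s}\|F\|_{L^s}$. Let $U$ be the open set where the uncentred
maximal function of $|F|^s$ exceeds $\lambda^s$. If $C_0(n,\La)$ is large, then
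$U\subseteq\Omega'$ and $|U|\le\ep$. Take a Whitney decomposition of $U$ into cubes
$Q_j$ \cite[Chapter~VI]{Stein}. The open dilated cubes $Q_j^*=\frac98Q_j$ lie in
$U$ and have bounded overlap, and $\fint_{Q_j}|F|\le C\lambda$. Moreover
$|F|\le\lambda$ almost everywhere outside $U$.

By \eqref{coercive}, the operator $D:W_0^{1,2}(Q_j^*)\to L^2(Q_j^*,dg)$ has closed
range. So we can write
\[
 F\,1_{Q_j}=D\chi_j+\zeta_j,\qquad \chi_j\in W_0^{1,2}(Q_j^*;\Sp^N),
\]
with $\zeta_j$ orthogonal to the range. Then $D\zeta_j=0$ in $Q_j^*$, so $\zeta_j$
is smooth there, and \eqref{lich} gives $\Delta_g|\zeta_j|\ge-|\zeta_j|$ weakly.
The De~Giorgi--Moser bound yields
$\sup_{Q_j}|\zeta_j|\le C|Q_j|^{-1/2}\|\zeta_j\|_{L^2}$. Hence
\[
 \|\zeta_j\|_{L^2}^2=\int_{Q_j}\langle F,\zeta_j\rangle\,dg
 \le C\lambda|Q_j|^{1/2}\|\zeta_j\|_{L^2}.
\]
Extend $\chi_j$ and $\zeta_j$ by zero. By the bounded overlap, $\sum\zeta_j$
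converges in $L^2$ and $\|\sum\zeta_j\|_{L^2}^2\le C\lambda^2\ep$. So
$\sum D\chi_j$ converges in $L^2$, and by \eqref{coercive} $\sum\chi_j$ converges
in $W_0^{1,2}(\Omega')$. The spinor $\tilde\Xi=\Xi-\sum\chi_j$ equals $\Xi$ outside
$U$, and $D\tilde\Xi=F\,1_{\R^n\setminus U}+\sum\zeta_j$. Thus
\[
 \|D\tilde\Xi\|_{L^2}^2\le C\lambda^{2-s}\|F\|_{L^s}^s+C\lambda^2\ep
 \le C\ep^{1-2/s}\|F\|_{L^s}^2,
\]
and we conclude by \eqref{coercive}.
\end{proof}

\begin{thm}\label{lusin}
Let $g$ be admissible, let $\al$ be as in Theorem~\ref{spinor}, and let
$P\in[2,\infty)$. Assume that $u\in C^\infty(\overline\Omega)$ satisfies
$\|du\|_{L^P(\Omega)}+\|\Delta_gu\|_{L^2(\Omega)}\le1$.
\begin{enumerate}[label=(\roman*)]
\item For each $\ep\in(0,1)$ there is a one-form $\be\in W^{1,2}(\Omega)$ with
\[
 |\be|_g\le\ep^{-\frac1P},\qquad
 \|\nabla\be\|_{L^2}\le C\ep^{-\frac1\al-\frac1P},\qquad
 |Q_0\cap\{\be\ne du\}|\le C\ep .
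\]
\item For $0<q<q_*:=(\frac12+\frac1\al+\frac1P)^{-1}$ we have
$\int_{Q_0}\big(|\nabla^2u|^q+|\Sc_g|^{q/2}\big)dg\le C$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\Psi$ from Theorem~\ref{spinor} and put $\Xi=\cl(du)\Psi$. The Clifford
relations give
\[
 D\Xi=-(\Delta_gu)\Psi-2\nabla_{\nabla u}\Psi-\cl(du)D\Psi .
\]
With $\frac1s=\frac12+\frac1P$, H\"older's inequality shows that
$\|D\Xi\|_{L^s}\le C\ep^{-1/\al}$. The spinor $\tilde\Xi$ of Lemma~\ref{trunc}
therefore satisfies $\|\nabla\tilde\Xi\|_{L^2}\le C\ep^{-1/\al-1/P}$. We set
\[
 k=\ep^{-1/P},\qquad \hat\Xi=\frac{\tilde\Xi}{\max\{1,|\tilde\Xi|/k\}},\qquad
 \be(X)=\langle\hat\Xi,\cl(X)\Psi\rangle .
\]
Then $|\be|\le k$ and $|\nabla\be|\le C(|\nabla\tilde\Xi|+k|\nabla\Psi|)$. Since
$\langle\cl(du)\Psi,\cl(X)\Psi\rangle=du(X)|\Psi|^2$, we have $\be=du$ wherever
$|\Psi|=1$, $\tilde\Xi=\Xi$ and $|du|\le k$. Each of these three conditions fails
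on a subset of $Q_0$ of measure at most $C\ep$. This proves (i).

Almost everywhere on $\{\be=du\}$ we have $\nabla\be=\nabla^2u$. Hence (i) and
Theorem~\ref{spinor} imply, for $t>1$,
\[
 \big|Q_0\cap\{|\nabla^2u|>t\text{ or }|\Sc_g|>t^2\}\big|
 \le C\ep+Ct^{-2}\ep^{-\frac2\al-\frac2P}.
\]
For $\ep=t^{-q_*}$ the right hand side is $Ct^{-q_*}$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main0}]
Use normal coordinates of $h$, dilated by a small factor $r$ depending on
$M,h,\La,\kappa$. We obtain finitely many charts, defined near
$\overline{\Omega'}$, such that the images of the interior of $Q_0$ cover $M$ and
$r^{-2}g$ is admissible, with constant $2\La$, for all $g\in\cM(\La,\kappa)$. The
Poincar\'e inequality on $M$ gives $\|du\|_{L^2}\le C\|\Delta_gu\|_{L^2}$, and then
\eqref{meyers} gives $\|du\|_{L^P}\le C\|\Delta_gu\|_{L^2}$ for some $P(n,\La)>2$.
So (i) follows from Theorem~\ref{lusin}(ii).

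For (ii), choose $\al$ and $P$ so large that $q<q_*$. If $\La-1$ is small,
depending on $n$ and $q$, and $r$ is small, then we are in the almost Euclidean
case for this $\al$, and $\|du\|_{L^P}\le C\|\Delta_gu\|_{L^n}$. We apply
Theorem~\ref{lusin}(ii) again.
\end{proof}

\begin{rem}\label{approx}
The form in Theorem~\ref{lusin}(i) satisfies
$\|\be-du\|_{L^2(Q_0)}\le C\ep^{1/2-1/P}$. As $P>2$ in the proof of
Theorem~\ref{main0}(i), a partition of unity gives the following. If
$g\in\cM(\La,\kappa)$, $\|\Delta_gu\|_{L^2}\le1$ and $\ep>0$, then there is a
one-form $\be$ on $M$ with $\|\be-du\|_{L^2}\le\ep$ and
$\|\be\|_{L^\infty}+\|\nabla\be\|_{L^2}\le C(M,h,\La,\kappa,\ep)$.
\end{rem}

\section{Limits of \texorpdfstring{$L^\infty$}{L-infinity}-metrics with scalar
curvature bounded from below}

In this section we prove Theorem~\ref{main1}(i)--(iii). In a chart we write
$m_i=\sqrt{\det g_i}$ and $\si_i=m_ig_i^{-1}$, so that
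$m_i\Delta_{g_i}u=\Div(\si_i\partial u)$. We use two results of Murat, Tartar and
Spagnolo: see \cite{Tartar}, and \cite{RRT} for differential forms.

The \emph{div--curl lemma} states that, if two sequences of forms converge weakly
in $L^2_{\mathrm{loc}}$ and their exterior derivatives are precompact in
$W^{-1,2}_{\mathrm{loc}}$, then their wedge products converge as distributions to
the wedge product of the limits. The \emph{compactness theorem for
$H$-convergence} provides a subsequence and a bounded, symmetric, uniformly
positive matrix field $\si$ with the following property. For each coordinate $x^b$
there are $w_i\weak x^b$ in $W^{1,2}$ such that $\Div(\si_i\partial w_i)$ is
precompact in $W^{-1,2}$ and $\si_i\partial w_i\weak\si\,\partial x^b$ in $L^2$.

Let $\omega_i\weak\omega$ be one-forms with $d\omega_i$ and $\Div(\si_i\omega_i)$
precompact in $W^{-1,2}_{\mathrm{loc}}$. Applying the div--curl lemma to both sides
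of $\si_i\omega_i\cdot\partial w_i=\omega_i\cdot\si_i\partial w_i$, we find
\begin{equation}\label{flux}
 \si_i\omega_i\weak\si\omega .
\end{equation}
This characterizes $\si$, so $\si$ transforms under changes of coordinates as the
$\si_i$ do. After taking a further subsequence, $m_i\weak m$ weakly-$*$ in
$L^\infty$, and we \emph{define} the $L^\infty$-metric $g$ by
\[
 g^{-1}=\si/m .
\]
If $g_i$ converges in measure, then $\si_i\to\si$ and $m_i\to m$ in measure, so
$g$ is the limit. For $\omega_i$ as above, and $\omega_i'\weak\omega'$ with
$d\omega_i'$ bounded in $L^2$, the div--curl lemma and \eqref{flux} give
\begin{equation}\label{divcurl}
 \langle\omega_i,\omega_i'\rangle_{g_i}\,m_i\to\langle\omega,\omega'\rangle_g\,m
 \qquad\text{as distributions.}
\end{equation}
So far the curvature has played no role.

\begin{proof}[Proof of Theorem~\ref{main1}(i)--(iii)]
We call a sequence $u_i\to u$ as in (ii) \emph{tame}. A tame sequence converges
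weakly in $W^{1,2}$. The limits of tame sequences are dense in $W^{1,2}(M)$, as we
now explain. For smooth $F$, the solutions of $u_i-\Delta_{g_i}u_i=F$ converge, by
\eqref{flux}, to the unique weak solution of $mu-\Div(\si\partial u)=mF$. If
$v\in W^{1,2}$ is orthogonal to all such $u$ for the inner product
$\int(muv+\si\partial u\cdot\partial v)$, then $\int mFv=0$ for all $F$, and so
$v=0$.

We call a sequence of one-forms $\be_i$ \emph{controlled} if
$\|\be_i\|_{L^\infty}+\|\nabla^{g_i}\be_i\|_{L^2}$ is bounded. Then $d\be_i$ and
$\Div(\si_i\be_i)$ are bounded in $L^2$. Let $\be_i^a\weak\be^a$ be controlled
sequences. The functions $\langle\be_i^a,\be_i^b\rangle_{g_i}$ are bounded in
$W^{1,2}\cap L^\infty$, and hence precompact in $L^2$. By \eqref{divcurl},
\begin{equation}\label{gram}
 \langle\be_i^a,\be_i^b\rangle_{g_i}\to\langle\be^a,\be^b\rangle_g
 \quad\text{strongly in }L^2\text{ and weakly in }W^{1,2}.
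\end{equation}
Let $u_i\to u$ be tame and $\ep>0$. By Remark~\ref{approx} there is a controlled
sequence with $\|\be_i-du_i\|_{L^2}\le\ep$, and each of its weak limits $\be$
satisfies $\|\be-du\|_{L^2}\le C\ep$. As $\ep$ is arbitrary, \eqref{gram} implies
\begin{equation}\label{strong}
 |du_i|_{g_i}\to|du|_g\quad\text{in }L^2 .
\end{equation}
By density, the differentials of the components of an embedding of $M$ into a
Euclidean space can be approximated in $L^2$ by weak limits $\be^a$ of controlled
subsequences. These span $T^*M$ outside a set of arbitrarily small measure. With
\eqref{gram}, this proves (iii).

Take $n$ of these sequences. In a chart, write
$\be_i^1\wedge\dots\wedge\be_i^n=J_im_i\,dx$. The functions $J_i$ are bounded in
$W^{1,2}\cap L^\infty$, because the volume form of $g_i$ is parallel. So
$J_i\to J$ in $L^2$ along a subsequence. By \eqref{gram},
\[
 J^2=\det\big(\langle\be^a,\be^b\rangle_g\big)=\frac{(\det\be)^2}{\det g},
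\]
where $\det\be$ is the determinant of the coefficients of $\be^1,\dots,\be^n$. On
the other hand, $n-1$ applications of the div--curl lemma give $Jm=\det\be$. Hence
$m=\sqrt{\det g}$ wherever $\det\be\ne0$, and so almost everywhere. This proves
(i). The first statement of (ii) is now \eqref{flux} and \eqref{strong}.

The rest of (ii) follows from two further facts. First, if $p\ge2$ and
$v_i\weak v$ in $W^{1,p}(M)$, then
\begin{equation}\label{lsc}
 \int_M|dv|_g^p\,dg\le\liminf_{i\to\infty}\int_M|dv_i|_{g_i}^p\,dg_i .
\end{equation}
To see this, pass to a subsequence with $|dv_i|_{g_i}m_i\weak\ell m$ in $L^p$. By
\eqref{divcurl} and \eqref{strong}, $|\langle du,dv\rangle_g|\le\ell|du|_g$ for all
limits $u$ of tame sequences, and by density for $u=v$. So $|dv|_g\le\ell$, and we
integrate $|dv_i|_{g_i}^p\ge p\ell^{p-1}|dv_i|_{g_i}-(p-1)\ell^p$ against $dg_i$.

Second, every smooth map $y:M\to\R^N$ is the uniform limit of maps $y_i$ with a
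common Lipschitz constant, such that
\begin{equation}\label{recovery}
 \langle dy_i^a,dy_i^b\rangle_{g_i}\to\langle dy^a,dy^b\rangle_g\quad\text{in measure.}
\end{equation}
Indeed, density, \eqref{strong}, polarization and a diagonal argument give smooth
$y_i\to y$ in $L^2$ for which \eqref{recovery} holds in $L^1$. Then
$|dy_i|_h\le C(y)+\ep_i$, for functions $\ep_i\to0$ in $L^2$. As in Acerbi--Fusco
\cite{AF}, $y_i$ has a Lipschitz constant independent of $i$ on the set where the
maximal function of $\ep_i$ is at most $1$. The measure of the complement tends to
$0$. We replace $y_i$ by a Lipschitz extension from this set. The new maps satisfy
\eqref{recovery}, and converge to $y$ in measure and hence uniformly.

Now \eqref{recovery} and the min--max principle show that the upper limit of the
$k$-th eigenvalue of $-\Delta_{g_i}$ is at most the $k$-th eigenvalue of
$-\Delta_g$. The opposite inequality for the lower limit follows from \eqref{lsc}
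and Rellich's theorem, applied to the eigenfunctions. Similarly, \eqref{recovery}
gives $\liminf d_{p,g_i}\ge d_{p,g}$, while \eqref{lsc} and Morrey's embedding give
$\limsup d_{p,g_i}\le d_{p,g}$. The $d_{p,g_i}$ are equicontinuous by Morrey's
inequality, so the convergence is uniform.
\end{proof}

\section{The distributional scalar curvature of the limit}

In a chart, the scalar curvature of a smooth metric can be written as
\[
 \Sc_g=\partial_bZ^b+L,\qquad Z^b=T^{abcd}(g)\,\partial_ag_{cd},\qquad
 T^{abcd}(g)=g^{ac}g^{bd}-g^{ab}g^{cd},
\]
where $L$ is quadratic in $\partial g$ with coefficients depending smoothly on $g$.

\begin{defi}[Lee--LeFloch \cite{LL}]
For an $L^\infty$-metric $g\in W^{1,2}_{\mathrm{loc}}$, with $m=\sqrt{\det g}$, the
distribution $(\Sc_g-\kappa)\,dg$ is given by
\[
 \zeta\mapsto\int\big(-Z^b\partial_b(\zeta m)+(L-\kappa)\zeta m\big)\,dx .
\]
It does not depend on the chart. We say that \emph{$\Sc_g\ge\kappa$ in the
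distributional sense} if it is non-negative.
\end{defi}

We first show that the inequality of Lemma~\ref{index} passes to the limit, and
linearize it. Put $\gamma=\phi_0^2/\int\phi_0^2\,dx$, extended by zero to $\R^n$.

\begin{lem}\label{linear}
Let $g$ be the limit in Theorem~\ref{main1}, written in a smooth chart containing
$\overline{B_1}$ in which it is $\La'$-bounded. Then $k=g-\delta$ satisfies
\[
 \int_{B_1}\big(\langle k,\partial^2\gamma\rangle-(\tr k)\Delta\gamma\big)dx
 \ge\kappa-C(n,\La')\big(\|k\|_{L^2(B_1)}+|\kappa|\big)^2 .
\]
\end{lem}

\begin{proof}
Let $y_i$ be the maps of \eqref{recovery} for the coordinate functions, and choose
positive numbers $\ep_i\to0$ with $|y_i-x|\le\ep_i$. Let $\chi_i$ be a cut-off
function with $\chi_i=0$ where $\varrho\le2\ep_i$, $\chi_i=1$ where
$\varrho\ge4\ep_i$, and $|\partial\chi_i|\le1/\ep_i$. The maps
$z_i=x+\chi_i(y_i-x)$ are uniformly Lipschitz and satisfy $|z_i-x|\le\varrho/2$.
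For $\Phi_i=\Phi_0\circ z_i$ we therefore have
$W_{g_i,\Phi_i}\ge c\varrho^{-4}-C$, with constants independent of $i$, and
$W_{g_i,\Phi_i}\to W_g$ in measure. Lemma~\ref{index} and \eqref{lich} give
functions $\phi_i=|\psi_i|$ with $\int\phi_i^2dg_i=1$ and
\[
 \int_{B_1}\Big(|d\phi_i|_{g_i}^2+\big(\tfrac\kappa4+W_{g_i,\Phi_i}\big)\phi_i^2\Big)dg_i\le0 .
\]
They are bounded in $H$, so a subsequence converges weakly in $H$ and strongly in
$L^2$ to some $\phi\ne0$. For the gradient term we use \eqref{lsc}. The potentials
are bounded from below, so we may truncate them from above and use $m_i\weak m$.
This gives $\cE_{g,\kappa}(\phi)\le0$.

Let $\nu=\|k\|_{L^2}+|\kappa|$. If $\nu>\nu_0(n,\La')$, the assertion is trivial.
Otherwise $\cE_{g,\kappa}(\phi_0)\le C\nu^2$ by Lemma~\ref{perturb}. With
$S=\partial^2f\ge I$ we have the expansions
\begin{align*}
 \tr\sqrt{Sg^{-1}S}&=\tr S-\tfrac12\langle k,S\rangle+O(\varrho^{-12}|k|^2),\\
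 g^{-1}&=I-k+O(|k|^2),\qquad m=1+\tfrac12\tr k+O(|k|^2).
\end{align*}
As $\phi_0$ vanishes to infinite order on $\partial B_1$, we obtain, up to an error
$O(\nu^2)$,
\begin{align*}
 \frac{\cE_{g,\kappa}(\phi_0)}{\int\phi_0^2\,dx}
 &=\frac\kappa4+\int\Big(-k(\partial f,\partial f)+\tfrac12\langle k,S\rangle
   +\tr k\,\big(|\partial f|^2-\tfrac12\Delta f\big)\Big)\gamma\,dx\\
 &=\frac\kappa4-\frac14\int\big(\langle k,\partial^2\gamma\rangle-(\tr k)\Delta\gamma\big)dx ,
\end{align*}
where we used $\partial^2\gamma=(4\,\partial f\otimes\partial f-2S)\gamma$. The claim
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(iv)]
Fix a chart in which $g\in W^{1,2}$. Constants now depend on the two-sided bounds
for $g$ in this chart. For a constant positive matrix $G$ and small $r>0$ let
\[
 \gamma_{G,r}(z)=r^{-n}\sqrt{\det G}\;\gamma(G^{1/2}z/r),\qquad
 Z_r^b(x,G)=T^{abcd}(G)\,(\gamma_{G,r}*\partial_ag_{cd})(x).
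\]
Let $g^r=\gamma_{I,r}*g$ and $I_r(x)=\fint_{B_{Cr}(x)}|\partial g|^2$. Given $x$,
we apply Lemma~\ref{linear} to the metrics $r^{-2}g_i$, in the coordinates
$z\mapsto x+rG^{-1/2}z$ with $G=g^r(x)$. There, $\kappa$ is replaced by
$r^2\kappa$, and $\|k\|_{L^2}^2\le Cr^2I_r(x)$ by the Poincar\'e inequality.
Dividing by $r^2$, we get
\[
 (\partial_{x^b}Z_r^b)(x,g^r(x))\ge\kappa-CI_r(x)-C\kappa^2r^2 .
\]
Both $|\partial_GZ_r|$ and $|\partial g^r|$ are at most $CI_r^{1/2}$. So the same
inequality holds for the divergence of the vector field $x\mapsto Z_r(x,g^r(x))$.
As $r\to0$, this field converges to $Z$ at the Lebesgue points of $g$ and
$\partial g$, and it is dominated by a multiple of the maximal function of
$|\partial g|$. Also $I_r\to|\partial g|^2$ in $L^1_{\mathrm{loc}}$. Hence
$\partial_bZ^b\ge\kappa-C|\partial g|^2$ as distributions. Testing with
mollifications of $\zeta m$, $\zeta\ge0$, we conclude that
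\begin{equation}\label{crude}
 (\Sc_g-\kappa)\,dg\ge-C|\partial g|^2dx .
\end{equation}
Thus $(\Sc_g-\kappa)\,dg$ is a signed Radon measure whose negative part has a
density $\mu\in L^1_{\mathrm{loc}}$.

The inequality \eqref{crude} holds in \emph{every} smooth chart. Let $x$ be a
Lebesgue point of $\mu$, and an $L^2$-Lebesgue point of $g$ and $\partial g$. A
quadratic change of coordinates makes the Christoffel symbols of $g$ vanish at $x$.
In the new chart $\fint_{B_r(x)}|\partial g|^2\to0$, and \eqref{crude} gives
$\mu(x)=0$. So $\mu=0$ almost everywhere.
\end{proof}

\section{Harmonic coordinates for continuous and almost continuous metrics}

We need harmonic coordinates for metrics which are only close to $\delta$ in
$L^\infty$. Their differentials may degenerate, but only slowly. The following
lemma is a Euclidean form of the transformation and canonical Reifenberg theorems
of Cheeger--Jiang--Naber \cite{CJN}, and uses no curvature bound.

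\begin{lem}\label{chart}
For any $P<\infty$ there exists $\ep(n,P)>0$ such that the following holds. Let $g$
be a measurable metric on $\Omega'$ with $|g-\delta|\le\ep$, and let
$y:\Omega'\to\R^n$ be $g$-harmonic with $\|\partial y-I\|_{L^2(\Omega')}\le\ep$.
Then $y$ is injective on $Q_0$, $\det\partial y>0$ almost everywhere on $Q_0$, and
\[
 \int_{Q_0}\big(|\partial y|^P+|(\partial y)^{-1}|^P\big)dx\le C(n,P).
\]
If $g$ is smooth, then $\partial y$ is invertible everywhere on $Q_0$. If $g$ is
continuous, then for each $x\in Q_0$
\[
 e(x,r):=\Big(\fint_{B_r(x)}|A_{x,r}^{-1}\partial y-I|^2\Big)^{1/2}\to0
 \quad\text{as }r\to0,\qquad\text{where }A_{x,r}:=\fint_{B_r(x)}\partial y .
\]
\end{lem}

\begin{proof}
Let $\si=\sqrt{\det g}\,g^{-1}$, $x\in Q_0$ and $r\le2n$. Let $\si_0$ be a constant
matrix close to $I$, and put $\omega=\sup_{B_r(x)}|\si-\si_0|$. Suppose that
$A_{x,r}$ is invertible and $e(x,r)\le\vartheta^{n/2}/2$, with
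$\vartheta\in(0,\frac12)$ to be chosen. Then
\begin{equation}\label{Achange}
 |A_{x,r}^{-1}A_{x,\rho}-I|\le\vartheta^{-n/2}e(x,r)\le\tfrac12
 \qquad\text{for }\rho\in[\vartheta r,r].
\end{equation}
Compare the harmonic map $v=A_{x,r}^{-1}y$ with the solution $v_0$ of
$\Div(\si_0\partial v_0)=0$ having the same values on $\partial B_r(x)$. The energy
estimate gives $\fint_{B_r(x)}|\partial v-\partial v_0|^2\le C\omega^2$. The
oscillation of $\partial v_0$ on $B_{\vartheta r}(x)$ is at most
$C\vartheta(e(x,r)+\omega)$. With \eqref{Achange}, and for a suitable
$\vartheta(n)$, we obtain
\begin{equation}\label{decay}
 e(x,\vartheta r)\le C\vartheta e(x,r)+C\vartheta^{-n/2}\omega\le\tfrac12e(x,r)+C\omega .
\end{equation}
We iterate with $\si_0=I$, starting from $r=2n$. For small $\ep$ this gives
\[
 e(x,r)\le C\ep,\qquad \det A_{x,r}>0,\qquad |A_{x,r}^{-1}|\le Cr^{-1/2}
 \qquad\text{for all }r\le2n .
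\]
If $g$ is continuous, then \eqref{decay} with $\si_0=\si(x)$ shows that
$e(x,r)\to0$. If $g$ is smooth, then $A_{x,r}-\partial y(x)=O(r)$, so
$\partial y(x)$ is invertible.

Let $z\in Q_0\setminus\{x\}$, $r=2|x-z|$ and $v=A_{x,r}^{-1}y$. Since
$\Div(\si\,\partial(v-\mathrm{id}))=-\Div(\si-I)$, the De~Giorgi--Moser bound and
the Poincar\'e inequality show that $v-\mathrm{id}$ has oscillation at most
$C\ep r$ on $\overline{B_{r/2}(x)}$. Hence $v(x)\ne v(z)$, and $y$ is injective.

The bound for $\partial y$ is \eqref{meyers}. For the inverse, let
$F=\log|(\partial y)^{-1}|$, in the operator norm, where $\det\partial y>0$, and
$F=\infty$ elsewhere. Let $Q\subseteq Q_0$ be a cube with circumscribed ball
$B_r(x)$. By Chebyshev's inequality, $|A_{x,r}^{-1}\partial y-I|\le\sqrt\ep$ outside
a subset of $Q$ of measure $C\ep|Q|$, and there
$|F-\log|A_{x,r}^{-1}||\le2\sqrt\ep$. The John--Str\"omberg theorem
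\cite{Stromberg} states the following. If a real function differs by at most $t$
from a constant $c_Q$ outside a sufficiently small fraction of each cube
$Q\subseteq Q_0$, then it differs from $c_{Q_0}$ by more than $\lambda$ on a set of
measure at most $C(n)e^{-c(n)\lambda/t}$. We apply this to $\min\{F,j\}$ and let
$j\to\infty$. This gives $|Q_0\cap\{F>\lambda\}|\le Ce^{-c\lambda/\sqrt\ep}$ for
$\lambda\ge1$, which proves the remaining claims for small $\ep$.
\end{proof}

\begin{thm}\label{localreg}
For any $q\in[1,2)$ and $P\in(n,\infty)$ there exists $\ep(n,q,P)>0$ such that the
following holds. Let $g_i$ be smooth metrics near $\overline{\Omega'}$ with
$|g_i-\delta|\le\ep$ and $\Sc_{g_i}\ge-\ep$, which converge to $g$ in measure. Let
$y:\Omega'\to\R^n$ be $g$-harmonic with $\|\partial y-I\|_{L^2(\Omega')}\le\ep$.
Then $y$ is a homeomorphism from the interior of $Q_0$ onto an open set $V$, both
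$y$ and $y^{-1}$ are in $W^{1,P}_{\mathrm{loc}}$, and the matrix
$g^{ab}=\langle dy^a,dy^b\rangle_g\circ y^{-1}$ and its inverse are in
$W^{1,q}_{\mathrm{loc}}(V)$.
\end{thm}

\begin{proof}
Fix $q'\in(q,2)$ and a large exponent $P'$, depending on $n,q,q',P$. Let $y_i$ be
the $g_i$-harmonic maps with $y_i-y\in W_0^{1,2}(\Omega')$. The energy estimate
gives $y_i\to y$ in $W^{1,2}$. For small $\ep$ and large $i$, Lemma~\ref{chart}
applies to $y$ and $y_i$ with exponent $P'$, and $\partial y_i$ is bounded in
$L^{P'}(\Omega)$ by \eqref{meyers}. In particular $y_i\to y$ uniformly on $Q_0$,
and $\partial y_i\to\partial y$ in $L^{n+2}(Q_0)$. Theorem~\ref{lusin}(ii), in the
almost Euclidean case, gives
\begin{equation}\label{hessy}
 \int_{Q_0}|\nabla^2y_i|_{g_i}^{q'}\,dx\le C .
\end{equation}

The set $V$ is open by invariance of domain. Let $V'\Subset V$ be a ball. For large
$i$ we have $V'\subseteq y_i(Q_0)$ by degree theory, and $y_i^{-1}$ is smooth on
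$V'$. Let $G_i=(\langle dy_i^a,dy_i^b\rangle_{g_i})\circ y_i^{-1}$, and put
$K_i=|\partial y_i|+|(\partial y_i)^{-1}|\ge1$. By the chain rule,
\[
 \big(|G_i|+|G_i^{-1}|\big)\circ y_i\le CK_i^2,\qquad
 \big(|\partial G_i|+|\partial(G_i^{-1})|\big)\circ y_i\le CK_i^6|\nabla^2y_i| .
\]
Moreover $\det\partial y_i\le CK_i^n$, and $K_i$ is bounded in $L^{P'}(Q_0)$. For
$P'$ large, a change of variables, \eqref{hessy} and H\"older's inequality show
that $G_i$ and $G_i^{-1}$ are bounded in $W^{1,q''}(V')$ for some $q''\in(q,q')$,
and that $y_i^{-1}$ is bounded in $W^{1,P}(V')$. Along a subsequence,
$y_i^{-1}\to y^{-1}$ uniformly, while $G_i\to G$ and $G_i^{-1}\to G^{-1}$ weakly in
$W^{1,q''}$ and almost everywhere. For $\zeta\in C_c^\infty(V')$,
\begin{align*}
 \int\zeta\,G^{ab}
 &=\lim_{i\to\infty}\int_{Q_0}\zeta(y_i)\langle dy_i^a,dy_i^b\rangle_{g_i}\det\partial y_i\,dx\\
 &=\int_{Q_0}\zeta(y)\langle dy^a,dy^b\rangle_g\det\partial y\,dx .
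\end{align*}
The change of variables formula holds for $W^{1,P}$-homeomorphisms with $P>n$. So
$G^{ab}=g^{ab}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
In both cases, a linear change of coordinates and a dilation about the given point
make $|g_i-\delta|$ and the negative part of $\Sc_{g_i}$ as small as required for
large $i$. In (ii) this uses that $\La$ is close to $1$. The $g$-harmonic map with
$y=x$ on $\partial\Omega'$ satisfies
$\|\partial y-I\|_{L^2}\le C\sup|g-\delta|$. So Theorem~\ref{localreg} proves (ii),
and it proves (i) for one pair of exponents.

In (i), the same chart works for all exponents. Let $x$ be an interior point of
$Q_0$, let $T(z)=x+r\,g(x)^{-1/2}z$, and consider the metrics $r^{-2}T^*g_i$ and the
map $\tilde y=r^{-1}g(x)^{1/2}A_{x,8nr}^{-1}\,y\circ T$. By Lemma~\ref{chart},
$\|\partial\tilde y-I\|_{L^2(\Omega')}\le Ce(x,8nr)\to0$ as $r\to0$. Hence, for any
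$q<2$ and $P<\infty$, Theorem~\ref{localreg} applies to $\tilde y$ when $r$ is
small and $i$ is large. As $\tilde y$ and $y$ differ by affine maps, this completes
the proof.
\end{proof}

\begin{rem}\label{sharp}
Theorem~\ref{main2}(i) fails for $q=2$. Near $0\in\mathbb C$ let
$g=e^{2v}|dz|^2$ with $v=\sqrt{\log(1/|z|)}$. In geodesic polar coordinates,
$g=d\rho^2+F(\rho)^2d\theta^2$, where $F'=1-\frac1{2v}$ is decreasing and
$F'(0)=1$. So $g$ is continuous in the chart $\rho e^{i\theta}$. Approximating $F'$
uniformly by smooth non-increasing functions which equal $1$ near $0$, we see that
$g$ is a uniform limit of smooth metrics with non-negative curvature. However,
$|\partial v|^2=(4|z|^2\log(1/|z|))^{-1}$ is not integrable. Thus $g$ is not of
class $W^{1,2}$ in the harmonic chart $z$. By Lewy's theorem on planar harmonic
homeomorphisms, any other harmonic chart differs from $z$ by a smooth
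diffeomorphism. The product with $\R^{n-2}$, in the product chart, shows the same
behaviour in every dimension.
\end{rem}

\end{document}
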